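\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\def\R{\mathbb R}
\def\Oh{\mathcal O}
\def\BB{\mathcal B}
\def\VV{\mathcal V}
\def\e{\varepsilon}
\newcommand{\lo}{\mathsf{lo}}
\newcommand{\hi}{\mathsf{hi}}
\newcommand{\Test}{\textsc{Test}}
\newcommand{\Return}{\textsc{Return}}
\newcommand{\Call}{\textsc{Call}}
\newcommand{\Unload}{\textsc{Unload}}
\newcommand{\Reset}{\textsc{Reset}}
\newcommand{\Clear}{\textsc{Clear}}

\begin{document}

\title{\bf A Robust Smoothed Lower Bound for the\\ Steepest Edge Simplex Method}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We show that the simplex method with the steepest edge rule does not have
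polynomial smoothed complexity. This answers a question of Spielman and Teng.
We construct a linear program with at most $n$ variables, at most $n$
constraints, and polynomially bounded entries, such that after \emph{any} change
of all its entries by at most $n^{-C}$ the method, started at the origin, needs
$n^{\Omega(\ln n/\ln\ln n)}$ pivots. The bound therefore does not depend on the
law of the perturbation. It applies to Gaussian noise and to the distributions
on spherical caps studied by B\"urgisser and Amelunxen. The same programs give
this bound for the rules of Dantzig and Bland, and a superpolynomial bound
persists for every rule whose edge is steepest up to a factor $n^{o(1)}$.
In the proof, the simplex method is made to measure the perturbation by its own
ratio tests and then to cancel it.
\end{abstract}

\section{Introduction}

Worst-case bounds say little about the behaviour of linear programming
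algorithms on typical data. For interior-point methods, the usual way beyond
the worst case leads through a condition number. By the work of
Renegar~\cite{Ren}, the number of iterations is controlled by the dimensions and
by the logarithm of the inverse distance from the input to the ill-posed inputs.
It then suffices to show that a random input is unlikely to be almost ill-posed.
For the simplex method there is no such reduction, and each pivot rule has to be
studied on its own. Our main concern is the steepest edge rule, which together
with its approximations is a standard choice in practice~\cite{FG}.

\subsection{Smoothed analysis}

In the \emph{smoothed analysis} of Spielman and Teng~\cite{ST}, an arbitrary
input is perturbed by random noise of relative size~$\sigma$. An algorithm has
\emph{polynomial smoothed complexity} if its expected cost is bounded by a
polynomial in the dimensions and in $1/\sigma$. Spielman and Teng proved this for
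a simplex method with the shadow vertex rule under Gaussian noise. Their bound
was improved in a series of papers, among them~\cite{Ver,DH,HLZ,BH}, all of which
use the same rule.

For interior-point methods, Dunagan, Spielman, and Teng~\cite{DST} gave a
smoothed analysis of Renegar's condition number. B\"urgisser and
Amelunxen~\cite{BA} showed, for the related GCC condition number, that such
estimates are \emph{robust}: they hold for a large class of distributions on
spherical caps. One would like smoothed analysis to be just as insensitive to
the details of the algorithm. In the closing section of~\cite{ST} it is suggested
that other pivot rules should also take polynomial time on perturbed data, and
the steepest edge rule is named as a candidate. We show that this fails for
every law of sufficiently small, but inverse polynomial, size.

\subsection{Pivot rules}

We consider linear programs
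\begin{equation}\label{eq:LP}
 \max\, c^Tx\quad\mbox{subject to}\quad Ax+s=b,\quad x\ge0,\quad s\ge0,
\end{equation}
with $b>0$. The simplex method starts at the origin $x=0$, whose basis consists
of the slack variables~$s$. At a basis $B$, each nonbasic variable $v$ has an
\emph{edge direction} $d^v$. This is the solution $(x,s)$ of $Ax+s=0$ that equals
$1$ at $v$ and vanishes outside $B\cup\{v\}$. The \emph{gain} (or reduced cost)
$g_v$ is the value of the objective function on~$d^v$. The \emph{steepest edge
rule} lets a variable maximizing $g_v/\|d^v\|_2$ enter the basis.
\emph{Dantzig's rule} maximizes $g_v$. \emph{Bland's rule} takes the first
variable of positive gain in a given order of all variables. We treat these rules
and their approximate versions together.

\begin{definition}\label{def:adm}
Let $\alpha\ge1$. A nonbasic variable $v$ with $g_v>0$ is
\emph{$\alpha$-admissible} if at least one of the following holds:
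\begin{itemize}
\item[(S)] $g_v/\|d^v\|_\infty\ge\alpha^{-1}\max_u g_u/\|d^u\|_1$;
\item[(D)] $g_v\ge\alpha^{-1}\max_u g_u$;
\item[(B)] $v$ is the first variable of positive gain.
\end{itemize}
\end{definition}

Condition (S) holds whenever the slope of the edge, in any $\ell_p$-norm, is
within a factor $\alpha$ of the best one. The choice among the admissible
variables is free. It may be random or depend on the past.

Exponential worst-case bounds for the three rules are due to Goldfarb and
Sit~\cite{GS}, Klee and Minty~\cite{KM}, and Avis and Chv\'atal~\cite{AC},
respectively. Black~\cite{Bla} extended the first of these to arbitrary norms.
Some lower bounds survive noise that leaves the zero entries untouched,
see~\cite[\S1.2]{BBHK}. The result closest in spirit to ours is due to Christ and
Yannakakis~\cite{CY}. They proved superpolynomial bounds for policy iteration
that hold for all small perturbations of the nonzero parameters of a Markov
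decision process. When every entry is perturbed, as in~\cite{ST}, the lower
bounds of~\cite{HLZ,BH} are polynomial in the dimension and in $1/\sigma$, and we
know of no earlier superpolynomial bound for the steepest edge rule.

\subsection{Main results}

\begin{theorem}\label{th:main}
There are constants $\gamma,C>0$ with the following property. Let $n\ge C$ and
$1\le\alpha\le n^\gamma$. Then there are a program $(\bar A,\bar b,\bar c)$ of the
form~\eqref{eq:LP}, where $\bar A$ has at most $n$ rows and at most $n$ columns
and all entries are bounded by $n^C$ in absolute value, and an order of its
variables, such that the following holds. For \emph{every} $(A,b,c)$ that differs
from $(\bar A,\bar b,\bar c)$ by at most $n^{-C}$ in each entry, we have $b>0$,
and every execution of the simplex method that starts at the origin and uses
$\alpha$-admissible entering variables makes at least
$$
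 \exp\Big(\frac{\gamma\,\ln^2 n}{\ln(\alpha\ln n)}\Big)
$$
nondegenerate pivots. It ends at an optimal basis, which is the same for all
these $(A,b,c)$.
\end{theorem}

The bound is $n^{\Omega(\ln n/\ln\ln n)}$ for constant $\alpha$, and it is
superpolynomial for $\alpha=n^{o(1)}$. Ties in the ratio test may be broken
arbitrarily. We emphasize that the starting basis is fixed before the
perturbation is made.

All programs near $(\bar A,\bar b,\bar c)$ are feasible and bounded, so this
program has Renegar condition number $n^{\Oh(1)}$. Hence the number of pivots is
not even bounded by a polynomial in $n$ and the condition number, whereas
interior-point methods depend only on its logarithm.

The next statement is phrased in the models of~\cite{ST} and~\cite{BA}, where all
constraints are perturbed, including the sign constraints. Consider
\begin{equation}\label{eq:LP2}
 \max\, f^Ty\quad\mbox{subject to}\quad Gy\le h,\quad y\in\R^d.
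\end{equation}
Here the steepest edge rule follows the edge direction that makes the smallest
angle with~$f$.

\begin{corollary}\label{cor:smooth}
There is a constant $C$ such that for all large $n$ there is a
program~\eqref{eq:LP2} with $d\le n$ and at most $2n$ constraints, in which $f$
and the rows of $(G,h)$ are unit vectors, with the following property. If each of
these vectors is moved by at most $n^{-C}$, then the first $d$ constraints define
a vertex, and the steepest edge method started there makes
$n^{\Omega(\ln n/\ln\ln n)}$ pivots.

In particular, this lower bound holds for the expected number of pivots if the
rows are drawn from arbitrary distributions on spherical caps of radius $n^{-C}$
around them, or if they are perturbed by Gaussian noise of standard deviation at
most $n^{-C-1}$.
\end{corollary}

We do not optimize the constants. The other candidates named in~\cite{ST}, the
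greatest improvement rule and randomized rules such as \textsc{Random-Edge}, are
not covered by our results.

Let us describe the idea. A long path must contain extremely small improvements.
For Dantzig's rule it must even contain extremely small basic variables, by a
theorem of Kitahara and Mizuno~\cite{KiM}. In the classical examples the small
scales are written into the data. Dense noise erases them, because a step of
length one moves every slack by an unknown amount of order~$\sigma$. We therefore
let the simplex method produce the small scales itself. Given a program $P'$, we
add rows and columns that cause the method to compare each slack of $P'$ with a
decreasing sequence of thresholds and to subtract a correction after each
successful comparison. Whatever the noise was, this leaves $P'$ with an accurate
copy of its right-hand side, shrunk by a polynomial factor. The method then solves
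$P'$ and resets it, $N$ times in a row. The steps inside $P'$ are short, and so
are the errors they cause. Hence the construction can be iterated. For constant
$\alpha$, each iteration multiplies the length of the path by $N$, but the number
of rows only by $\Oh(\ln N)$.

Steering the simplex method by a clock built into the program is familiar
from~\cite{DS,FS}. Trading a factor in the number of variables for a polynomial
factor in precision, which leads to the exponent $\ln^2n$, is analogous to the
differencing method of Karmarkar and Karp~\cite{KK}.

Section~\ref{se:prelim} introduces weighted programs and a notion of perturbed
pivot step. In Section~\ref{se:lower} we state our main technical result
(Theorem~\ref{th:tech}) and derive Theorem~\ref{th:main} and
Corollary~\ref{cor:smooth} from it. The construction and the proof of
Theorem~\ref{th:tech} are given in Section~\ref{se:constr}.

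\section{Preliminaries}\label{se:prelim}

\subsection{Gains, prices, and parameters}

For a program~\eqref{eq:LP} we put $F:=[A\ I]$. The variables belonging to the
columns of $A$ are called \emph{structural}. From now on $x$ denotes the vector of
all variables, and cost vectors are extended by zero to the slack variables. We
use the same symbol for a variable and for its value. The \emph{prices} of the
rows at a basis $B$ are the entries of the solution $\pi$ of $\pi^TF_B=c_B^T$.
They determine the gains by
$$
 g_v=c^Td^v=c_v-\pi^TF_v .
$$

We fix integers $\alpha\ge1$ and $N\ge2$ and set
$$
 Q:=100\alpha,\qquad \theta:=Q^{-4},\qquad X:=N^3,\qquad R:=N^8 .
$$
Let $D$ be the least integer with $(1-\theta/4)^D\le R^{-2}$. Then
$Q^4\le D\le 1+64\,Q^4\ln N$. We put
$$
 K:=\Big\lfloor\frac{\ln N}{\ln(6D)}\Big\rfloor
$$
and assume throughout that $K\ge1$. In particular, $Q^{4K}\le(6D)^K\le N$.

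\subsection{Weighted programs}

A \emph{weighted program} is a program~\eqref{eq:LP} together with a total order
of all its variables, a weight $\omega_v>0$ for each variable $v$, and a matrix
$W$ whose rows are linear forms in the structural variables. These forms are
called \emph{ballast forms}. Later on, the weights will become scalings of the
variables, and the ballast forms will become additional slack variables that
dominate the norm of an edge.

For a nonbasic variable $v$ with $g_v>0$ we define its \emph{scores}
$$
 \lo(v):=\frac{g_v}{\max\{\omega_v,\ \|Wd^v\|_1+R^{-2}\}},\qquad
 \hi(v):=\frac{g_v}{\min\{\omega_v,\ \|Wd^v\|_\infty\}}\in(0,\infty].
$$
If $g_v\le0$, both scores are defined to be zero.

\begin{definition}\label{def:dom}
A nonempty set $S$ of nonbasic variables is \emph{dominant} at $B$ if
\begin{enumerate}
\item $g_v\ge R^{-3}$ for all $v\in S$;
\item $\lo(v)\ge2\alpha\,\hi(u)$ for all $v\in S$ and all nonbasic $u\notin S$;
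\item every nonbasic variable that precedes all elements of $S$ has gain at most
$-R^{-3}$.
\end{enumerate}
A \emph{schedule} consists of a set $\BB$ of bases containing the slack basis
$B^0$, a basis $B^*\in\BB$ at which all nonbasic variables have gain at most $-1$,
and a dominant set $S(B)$ for each $B\in\BB\setminus\{B^*\}$.
\end{definition}

\subsection{Perturbed pivot steps}

Fix a weighted program with a schedule. A \emph{state} is a pair $(B,x)$, where
$B$ is a set of variables and $x\ge0$ vanishes outside~$B$. We do not require that
$Fx=b$.

Suppose that $B\in\BB\setminus\{B^*\}$. A \emph{step} from $(B,x)$ is made as
follows. Choose any $v\in S(B)$ and any vector $\tilde d$ supported on
$B\cup\{v\}$ such that
\begin{equation}\label{eq:step}
 \tilde d_v=1,\qquad \|\tilde d-d^v\|_\infty\le R^{-6}.
\end{equation}
The \emph{length} of the step is $\tau:=\sup\{\tau'\mid x+\tau'\tilde d\ge0\}$. If
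it is finite, choose any $u\in B$ with $\tilde d_u<0$ and $x_u+\tau\tilde d_u=0$.
The next state is $((B\setminus\{u\})\cup\{v\},\,x+\tau\tilde d)$.

A \emph{run} is a maximal sequence of consecutive steps. Its length is the sum of
the lengths of its steps. A run that ends at $B^*$ has stayed in $\BB$ throughout.
Every finite sequence of consecutive steps is the beginning of a run.

\section{Robust lower bounds}\label{se:lower}

\subsection{A weighted program with long runs}

The proof of the following result is deferred to Section~\ref{se:constr}.

\begin{theorem}\label{th:tech}
There is a weighted program with a schedule such that the following hold.
\begin{enumerate}
\item There are at most $N^2$ rows, $3N^2$ structural variables, and $N^2$ ballast
forms. The entries of $A,b,c,W$ are bounded by $R$ in absolute value, $b_r\ge1$
for all $r$, and $R^{-2}\le\omega_v\le R$ for all $v$.
\item We have $\|F_B^{-1}\|_\infty\le R^2$ for $B\in\BB$, and $\lo(v)\ge R^{-1}$
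for $v\in S(B)$.
\item Suppose that a run starts at $B^0$ with $|s_r-b_r|\le b_r/20$ for all $r$.
Then it ends at $B^*$, it contains at least $N^K$ steps of positive length, and
all its states satisfy $\|x\|_\infty\le R$.
\end{enumerate}
\end{theorem}

\subsection{Proof of Theorem~\ref{th:main}}

We may round $\alpha$ up to an integer. Put $N:=\lfloor\sqrt{n/3}\rfloor$. If
$\gamma$ is small and $n$ is large, then $6D\le N$. Hence $K\ge1$ and
$K=\Omega(\ln n/\ln(\alpha\ln n))$. It suffices to force $N^K$ nondegenerate
pivots. All constants implied by $\Oh(1)$ below are absolute.

Take the weighted program of Theorem~\ref{th:tech}. Pass to the variables
$\hat x_v:=\omega_vx_v$ and multiply row $r$ by $\omega_{s_r}$, so that its slack
variable has coefficient one again. For each ballast form $w$ add the constraint
$R^7w(x)\le R^{10}$. The result is our program $(\bar A,\bar b,\bar c)$. It has at
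most $2N^2$ rows and $3N^2$ structural variables, and its entries are bounded by
$N^{\Oh(1)}$. We put the new \emph{ballast slacks} last in the order.

For $B\in\BB$ let $\hat B$ consist of $B$ and all ballast slacks. At $\hat B$ the
gains and edge directions are
$$
 \hat g_v=\frac{g_v}{\omega_v},\qquad
 \hat d^v=\frac1{\omega_v}\big((\omega_ud^v_u)_u,\ -R^7Wd^v\big).
$$
We have $\|d^v\|_\infty\le R^3$, so $\sum_u\omega_u|d^v_u|\le R^5$. For $g_v>0$ it
follows that
\begin{equation}\label{eq:sandwich}
 \lo(v)\le\hat g_v\le\hi(v),\qquad
 \lo(v)\le\frac{R^7\hat g_v}{\|\hat d^v\|_1}
       \le\frac{R^7\hat g_v}{\|\hat d^v\|_\infty}\le\hi(v).
\end{equation}

Now change every entry of $(\bar A,\bar b,\bar c)$ by at most $\sigma:=n^{-C}$.
The unperturbed matrix of $\hat B$ is block triangular, and its diagonal blocks
are a rescaling of $F_B$ and an identity matrix. So its inverse has norm
$N^{\Oh(1)}$. By the Neumann series, $\hat B$ remains a basis if $C$ is large, and
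its gains and edge directions change by at most $\sigma N^{\Oh(1)}$. The same is
true for the quotients in~\eqref{eq:sandwich}, since every edge direction has an
entry equal to one.

Let $B\ne B^*$, $v\in S(B)$, and let $u\notin S(B)$ be nonbasic. Then
$$
 \alpha^{-1}\lo(v)-\hi(u)\ge(2\alpha R)^{-1}.
$$
By~\eqref{eq:sandwich}, for large $C$ the variable $u$ satisfies neither (S) nor
(D) in the perturbed program. It does not satisfy (B) either, by conditions 1 and
3 of Definition~\ref{def:dom}. Thus $\hat B$ is not optimal, and every
$\alpha$-admissible variable at $\hat B$ belongs to $S(B)$.

Consider an execution of the simplex method on the perturbed program. We drop the
ballast slacks from its vertices and return to the variables
$x_v=\hat x_v/\omega_v$. For large $C$, the first vertex satisfies the hypothesis
of Theorem~\ref{th:tech}(3), and the perturbed edge directions at the bases
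$\hat B$, normalized at the entering variable, satisfy~\eqref{eq:step}.

We claim that every pivot is a step. Suppose this is true so far. The next
entering variable lies in $S(B)$, and its perturbed direction defines a step. By
Theorem~\ref{th:tech}(3), this step has finite length and $\|x\|_\infty\le R$
along it. Hence $|R^7w(x)|\le3N^2R^9<R^{10}/2$ for all ballast forms, and the
perturbed ballast slacks stay positive. So they play no role in the ratio test,
which proves the claim.

The execution therefore reaches $\hat B^*$ after at least $N^K$ nondegenerate
pivots. There all perturbed gains are negative. \hfill$\Box$

\subsection{Proof of Corollary~\ref{cor:smooth}}

Apply Theorem~\ref{th:main} with $\alpha=2$, and let $d$ be the number of columns
of~$\bar A$. Let the columns of $\bar G$ be an orthonormal basis of
$\ker[\bar A\ I]$. We use the index $1$ for the first $d$ rows and the index $2$
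for the others. Put $\bar h_1:=0$, $\bar h_2:=\bar b$, and
$\bar f:=-\bar G_1^T\bar c$. From $\bar G_2=-\bar A\bar G_1$ we get
$\|\bar G_1^{-1}\|_2\le1+\|\bar A\|_2=n^{\Oh(1)}$.

Let $(G,h,f)$ be close to $(\bar G,\bar h,\bar f)$. In terms of the slack vector
$h-Gy$, the program~\eqref{eq:LP2} takes the form~\eqref{eq:LP} with
$$
 A=-G_2G_1^{-1},\qquad b=h_2+Ah_1,\qquad c=-G_1^{-T}f .
$$
For the unperturbed data this is $(\bar A,\bar b,\bar c)$. A perturbation of size
$\sigma\le n^{-C}$, with $C$ large, changes it by at most $\sigma n^{\Oh(1)}$.
Moreover, the singular values of $G$ then lie in $[2/3,4/3]$. An edge that is
steepest in $\R^d$ is thus steepest up to a factor two for the euclidean norm of
the slack vector. So it satisfies (S), and Theorem~\ref{th:main} applies.

The vector $\bar f$ and the rows of $(\bar G,\bar h)$ are nonzero and have norm
$n^{\Oh(1)}$. Normalizing them does not change the path and only affects the
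constant~$C$. Finally, Gaussian noise of standard deviation at most $n^{-C-1}$
moves all rows by at most $n^{-C}$ with probability $1-o(1)$. \hfill$\Box$

\section{A self-calibrating linear program}\label{se:constr}

In this section we prove Theorem~\ref{th:tech}. We construct weighted programs
$P_0,\dots,P_K$ with schedules $\BB_0,\dots,\BB_K$. The program $P_0$ has no rows
and no variables, and its only basis is $B^0=B^*=\emptyset$. All statements below
are proved by induction on~$j$. We write $\Omega_j:=Q^{2j}$.

\subsection{The construction}\label{se:def}

Let $1\le j\le K$ and let $P':=P_{j-1}$ have the data $A',b',c'$ and $m'$ rows.
We call its rows and variables \emph{old}. For $1\le r\le m'$ and $i\ge1$ put
$$
 \beta_r:=\frac{b'_r}{R},\qquad \delta_i:=(1-\theta/4)^{i-1},\qquad
 a_{ri}:=\beta_r+\delta_i,\qquad e_i:=\theta\delta_i .
$$
We will have $b'_r\in\{1,X\}$. Therefore
\begin{equation}\label{eq:ae}
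 R^{-1}\le a_{ri}-e_i\le a_{ri}\le2,\qquad \sum_ie_i\le4,\qquad
 \delta_{D+1}\le R^{-2}<\delta_D .
\end{equation}

\paragraph{Workers.}
For each old row $r$ we introduce structural variables $h_r$ and $z_{ri},y_{ri}$,
where $1\le i\le D$. We modify the old row and add $D$ new rows with slack
variables $\bar y_{ri}$:
\begin{align}
 (A'x')_r+h_r+\sum_{i=1}^D(a_{ri}z_{ri}+e_iy_{ri})+s_r&=1,\label{eq:old}\\
 z_{ri}+y_{ri}+\bar y_{ri}&=1.\label{eq:digit}
\end{align}
Here $x'$ denotes the old structural variables. These rows form the \emph{worker
system}, and their variables are the \emph{workers}. The triple
$z_{ri},y_{ri},\bar y_{ri}$ is the \emph{digit} $(r,i)$. At a given basis, a digit
is \emph{settled} if $z_{ri}$ is nonbasic and exactly one of $y_{ri},\bar y_{ri}$
is basic.

\paragraph{Commands.}
Every structural variable, at any level of the recursion, is named $z,h,y,p$, or
$q$. Its \emph{base cost} is $-3Q$ for the names $z,h$ and $-Q$ for the names
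$y,p,q$. Unless stated otherwise, these letters refer to the variables introduced
at level~$j$.

We define cost vectors $I_0,\dots,I_T$ on the workers, called \emph{commands}.
Both $I_0$ and $I_T$ are the base cost, and we call $I_T$ the command \Clear. For
$0<t<T$, the command $I_t$ gives every $y_{ri}$ the cost $-2Qe_i$. All other
structural workers have their base cost, with the following exceptions.
\begin{center}
\begin{tabular}{ll}
$\Test(r,i)$ & $z_{ri}$ has cost $a_{ri}/16$ and $h_r$ has cost $1/8$.\\
$\Return(r)$ & $h_r$ has cost $-1/8$.\\
\Call & The old variables have the costs $c'$.\\
\Unload & The variables $p_k,q_k$ of level $j-1$ have the costs $1/R,\,-2/R$.\\
\Reset & No exception.
\end{tabular}
\end{center}
The sequence $I_1,\dots,I_{T-1}$ begins with
$$
 \Test(r,1),\ \Return(r),\ \dots,\ \Test(r,D),\ \Return(r)
$$
for $r=1,\dots,m'$. It continues with $N$ copies of the triple \Call, \Unload,
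\Reset. Thus $T=2Dm'+3N+1$.

\paragraph{The clock.}
For $1\le k\le T$ we introduce a \emph{cell}. It has structural variables
$p_k,q_k$, slack variables $\bar p_k,\bar q_k$, and the two rows
\begin{align}
 p_k-q_k+\bar p_k&=X,\label{eq:c1}\\
 q_k+(I_{k-1}-I_k)^Tx-(Q-1)(p_{k+1}-q_{k+1})+\bar q_k&=X,\label{eq:c2}
\end{align}
where $p_{T+1}=q_{T+1}:=0$. The program $P_j$ has the
rows~\eqref{eq:old}--\eqref{eq:c2} and the objective function
$$
 c^Tx:=I_0^Tx+\sum_{k=1}^Tp_k+(Q-1)(p_1-q_1).
$$
Cell $k$ is \emph{off}, \emph{armed}, or \emph{on} if its basic variables are
$\{\bar p_k,\bar q_k\}$, $\{p_k,\bar q_k\}$, or $\{p_k,q_k\}$, respectively. A
basis of $P_j$ is \emph{idle} if it contains the slack basis of the worker system
and every cell is in one of these three positions. The slack basis $B^0$ is the
idle basis with all cells off. We define $B^*$ as the idle basis with all cells
on.

The objective function of $P'$ gives the workers of $P'$ their base cost. Hence
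$I_t-I_0$ is supported on the variables $z,h,y$ of level $j$ and the variables
$p,q$ of level $j-1$.

\paragraph{Weights, ballast, and order.}
We keep the old weights and ballast forms. The new variables $z,y,q,\bar q$ get
the weight $R^{-2}$, the variables $h,\bar y$ get $\Omega_{j-1}$, and $p,\bar p$
get $\Omega_j$. The new ballast forms are
\begin{equation}\label{eq:ballast}
 w_r:=\Omega_{j-1}\Big(h_r-\sum_{i=1}^D(a_{ri}-e_i)\,y_{ri}\Big)
 \qquad\mbox{and}\qquad \Omega_j(p_k-q_k)
\end{equation}
for $r\le m'$ and $k\le T$. The order is
$$
 \mbox{old variables}\prec z\prec h\prec y\prec p_1\prec q_1\prec\dots\prec
 p_T\prec q_T\prec\bar y\prec\bar q\prec\bar p .
$$
The old variables keep their order, and the order within each other group is
arbitrary. We regard the worker system as a weighted program whose ballast forms
are the old ones and the~$w_r$.

\paragraph{Size.}
The number $m_j$ of rows satisfies
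$$
 m_j=(1+D)m_{j-1}+2T\le6Dm_{j-1}+8N,
$$
so $m_j\le16N(6D)^{j-1}\le N^2$. Level $j$ adds at most $3(m_j-m_{j-1})$
structural variables and at most $m_j-m_{j-1}$ ballast forms. All entries of $F$
are bounded by $4Q$ in absolute value, and $\Omega_j\le N$. In particular, $P_K$
satisfies part~1 of Theorem~\ref{th:tech}.

\subsection{Entering variables}

We first check that the clock issues the commands one after another.

\begin{lemma}\label{le:clock}
Let $V$ be a basis of the worker system, and let every cell be off, armed, or on.
Together they form a basis $B$ of $P_j$. Suppose that the cells $1,\dots,t$ are
on, that cell $t+1$ (if $t<T$) is off or armed, and that all others are off.
\begin{enumerate}
\item The clock rows have prices in $\{0,1,Q\}$. The prices of the worker rows and
the gains and scores of the workers are those at $V$ in the worker system with
cost vector $I_t$. The edge direction of a worker restricts to its edge direction
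in the worker system.
\item Nonbasic slack variables of the clock have gain at most $-1$. For $k\ge t+2$
we have $\hi(p_k)=1/\Omega_j$, and $q_k$ has gain zero.
\item If cell $t+1$ is off, then $q_{t+1}$ has negative gain, $p_{t+1}$ has gain
$Q$, and $Q/(2\Omega_j)\le\lo(p_{t+1})\le\hi(p_{t+1})=Q/\Omega_j$. If the cell is
armed, then $q_{t+1}$ has gain $1$ and $\lo(q_{t+1})=R^2$.
\end{enumerate}
\end{lemma}

\begin{proof}
Consider a system $Fx=f$ with $x$ supported on $B$. The worker rows contain no
clock variables and determine the workers. Row~\eqref{eq:c1} determines $p_k-q_k$
and $\bar p_k$, because one of the two is zero. Then row~\eqref{eq:c2} determines
$q_k$ and $\bar q_k$. So $B$ is a basis.

Give row~\eqref{eq:c1} the price $Q$ if cell $k$ is armed or on, give
row~\eqref{eq:c2} the price $1$ if the cell is on, and give all other clock rows
the price zero. Then all basic clock variables have gain zero, so these are the
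true prices. They yield the stated gains, and the gain $1$ for $p_k$ with
$k\ge t+2$. On the workers they turn the cost vector $I_0$ into
$I_0-\sum_{k\le t}(I_{k-1}-I_k)=I_t$.

The form $p_k-q_k$ vanishes on $d^v$ unless $v=\bar p_k$, or cell $k$ is off and
$v\in\{p_k,q_k\}$. In these cases it equals $\pm1$. The direction of a clock
variable vanishes on the workers. This gives the assertions about scores.
\end{proof}

Next we list, for each command $I_t$, a set $\VV_t$ of bases of the worker system.
\begin{itemize}
\item For $I_0$, we take only the slack basis.
\item For $\Test(r,i)$, all digits other than $(r,i)$ are settled. The remaining
basic variables are the $s_{r'}$ with $r'\ne r$ and one of the six pairs in
Table~\ref{tab:test}.
\item For $\Return(r)$, all digits are settled. The remaining basic variables are
the $s_{r'}$ with $r'\ne r$ and one of $h_r,s_r$.
\item For the other commands, all digits are settled and the remaining basic
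variables form a basis $B'$ of $P'$. For \Call\ we require $B'\in\BB_{j-1}$. For
\Unload, $B'$ is idle with no cell off. For \Reset, it is idle with no cell on.
For \Clear, it is the slack basis.
\end{itemize}

\begin{table}[ht]
\centering
\renewcommand{\arraystretch}{1.25}
\begin{tabular}{c|c|l|c}
basic pair & prices of \eqref{eq:old}, \eqref{eq:digit} & positive gains & $S$\\ \hline
$s,\bar y$ & $0,\ \ 0$ & $g_z=a/16,\ \ g_h=1/8$ & $\{z\}$\\
$s,z$ & $0,\ \ a/16$ & $g_h=1/8$ & $\{h\}$\\
$z,\bar y$ & $1/16,\ \ 0$ & $g_h=1/16$ & $\{h\}$\\
$h,z$ & $1/8,\ \ -a/16$ & $g_y=a/16-e',\ \ g_{\bar y}=a/16$ & $\{y\}$\\
$h,\bar y$ & $1/8,\ \ 0$ & none & --\\
$h,y$ & $1/8,\ \ -e'$ & $g_{\bar y}=e'$ & --
\end{tabular}
\caption{The variables $s,h,z,y,\bar y$ under $\Test(r,i)$. The indices $r,i$ are
omitted, and $e':=(2Q+1/8)e\le a/32$.}\label{tab:test}
\end{table}

For $0<t<T$ we call $\bar y_{ri}$ \emph{dormant} if its digit is settled with
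$y_{ri}$ basic. We call $V\in\VV_t$ \emph{finished} if, under $I_t$, every
nonbasic worker is dormant or has gain at most $-R^{-3}$. The dormant variables
have positive gain, but their scores are too small for them to be chosen. This is
how the outcomes of the tests are remembered.

\begin{lemma}\label{le:commands}
Let $V\in\VV_t$ and consider the worker system with cost vector $I_t$. All prices
are bounded by $Q$ in absolute value, and dormant variables satisfy
$\hi\le1/\Omega_j$. If $V$ is not finished, there is a dominant set $S$ whose
elements satisfy $\lo\ge1/(32\Omega_{j-1})$. For $t<T$ this set contains no
$\bar y_{ri}$.
\end{lemma}

\begin{proof}
The case $t=0$ is clear. Under \Clear, the old rows have price zero, and the
rows~\eqref{eq:digit} have price $0$ or $-Q$. Let $S$ be the set of nonbasic
$\bar y_{ri}$. They have gain $Q$ and $\lo\ge Q/(3\Omega_{j-1})$. All other gains
are at most $-Q$. The basis is finished exactly if it is the slack basis.

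Now let $0<t<T$. In each case below, the prices $\pi_r$ of the old rows satisfy
$|\pi_r|\le Q$. Consider a settled digit $(r,i)$. If $\bar y_{ri}$ is basic, then
row~\eqref{eq:digit} has price zero and $y_{ri}$ has the gain
$$
 -e_i(2Q+\pi_r)\le-Qe_i\le-R^{-3}.
$$
If $y_{ri}$ is basic, then that row has the price $-e_i(2Q+\pi_r)$, so the dormant
variable $\bar y_{ri}$ has gain at most $3Qe_i$. In its edge direction, $y_{ri}$
has the entry $-1$, the other $y_{ri'}$ have the entry zero, and $h_r$ has the
entry $0$ or~$e_i$. So the value of $w_r$ on this direction is at least
$\Omega_{j-1}(a_{ri}-e_i)\ge\Omega_{j-1}(1-\theta)\delta_i$. Hence
$$
 \hi(\bar y_{ri})\le\frac{3Q\theta}{(1-\theta)\Omega_{j-1}}\le\frac1{\Omega_j}.
$$
A nonbasic $h_r$, or the variable $z_{ri}$ of a settled digit, has gain at most
$-3Q+2Q+3Q\theta\le-1$ whenever it has its base cost. We have
$1/(32\Omega_{j-1})\ge2\alpha/\Omega_j$, and the $\bar y_{ri}$ come after all other
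workers. So none of the variables just discussed can violate dominance, and it
remains to look at the others.

\smallskip
\emph{The command $\Test(r,i)$.}
The only old row that can have a nonzero price is row $r$, and $|\pi_r|\le1/8$.
So the old structural variables have gain at most $-Q+4Q/8\le-1$. The prices and
the positive gains of the five remaining variables are shown in
Table~\ref{tab:test}. By~\eqref{eq:ae}, their other gains are at most $-R^{-3}$.
The last two bases in the table are finished.

In lines two and three, the direction of $h$ changes only the ballast form $w_r$,
by the amount $\Omega_{j-1}$. Hence $\lo(h)\ge1/(32\Omega_{j-1})$. In line one, the
direction of $z$ changes no ballast form. In line four, the direction of $y$ has
the entries $1,-1,a-e$ at $y,z,h$, so by~\eqref{eq:ballast} it changes no ballast
form either. In these two lines the element of $S$ therefore has
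$$
 \lo\ge R^2a/32\ge R/32\ge2\alpha .
$$
Its competitor is $h$ in line one and $\bar y$ in line four. The competitor comes
later in the order, has weight $\Omega_{j-1}$, and changes $w_r$ by $\Omega_{j-1}$
or $a\Omega_{j-1}$, respectively. So it has $\hi\le1$, and $S$ is dominant.

\smallskip
\emph{The command $\Return(r)$.}
The old structural variables have gain at most $-1$ as before. If $s_r$ is basic,
then $V$ is finished. Otherwise take $S:=\{s_r\}$. This variable has gain $1/8$
and weight at most $\Omega_{j-1}$, and its direction changes only $w_r$, by
$-\Omega_{j-1}$. Hence $\lo(s_r)\ge1/(16\Omega_{j-1})$.

\smallskip
Under the remaining three commands, the direction of an old variable vanishes on
all new workers. So the prices of the old rows and the gains and scores of the old
variables can be computed in $P'$ at the basis $B'$. In the rest of this proof,
$p,q,\bar p,\bar q$ refer to the clock of~$P'$.

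\smallskip
\emph{The command \Call.}
If $B'$ is the basis $B^*$ of $P'$, then $V$ is finished. Otherwise take
$S:=S(B')$ and apply Proposition~\ref{pro:schedule} below to $P_{j-1}$.

\smallskip
\emph{The command \Unload.}
The worker rows of $P'$ have price zero. The price of row~\eqref{eq:c2} is $-1/R$
if its cell is on, and zero if it is armed. The price of row~\eqref{eq:c1} in cell
$k$ is $(2-Q)/R$ if $k>1$ and cell $k-1$ is on, and $1/R$ otherwise. Hence the
structural workers of $P'$ have gain at most $-Q+4QN^2/R\le-1$, and each nonbasic
$q_k$ has gain $-1/R$.

If all cells are armed, then each $\bar p_k$ has gain $-1/R$ and $V$ is finished.
Otherwise let $S$ be the set of nonbasic $\bar q_k$. They have gain $1/R$ and their
directions change no ballast form, so $\lo=R$. The variables $\bar p_k$ come later
in the order and have $\hi\le1$.

\smallskip
\emph{The command \Reset.}
Row~\eqref{eq:c1} of an armed cell has the price $-Q$, and all other prices of
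$P'$ vanish. Let $S$ be the set of nonbasic $\bar p_k$. They have gain $Q$ and
$\lo\ge Q/(2\Omega_{j-1})$. All other nonbasic old variables have gain at most
$-Q$. The basis is finished exactly if all cells are off.
\end{proof}

We can now define the schedule $\BB_j$. It consists of the bases in
Lemma~\ref{le:clock} for which $V\in\VV_t$, where cell $t+1$ may be armed only if
$V$ is finished. If $V$ is not finished, $S(B)$ is the set $S$ constructed in
Lemma~\ref{le:commands}. If $V$ is finished and $t<T$, then $S(B):=\{p_{t+1}\}$
when cell $t+1$ is off, and $S(B):=\{q_{t+1}\}$ when it is armed. The only
remaining basis is $B^*$.

\begin{proposition}\label{pro:schedule}
This is a schedule of $P_j$. At each $B\in\BB_j$ all prices are bounded by $Q$ in
absolute value, and $\lo(v)\ge Q/(2\Omega_j)$ for $v\in S(B)$.
\end{proposition}

\begin{proof}
We combine Lemmas~\ref{le:clock} and~\ref{le:commands}, which give the bounds on
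the prices and on $\lo$. At $B^*$ the nonbasic workers have gain at most $-Q$ and
the slack variables of the clock have gain at most $-1$.

Suppose that $V$ is not finished. The clock variables have $\hi\le Q/\Omega_j$,
and
$$
 \frac1{32\,\Omega_{j-1}}=\frac{Q^2}{32\,\Omega_j}\ge2\alpha\,\frac{Q}{\Omega_j}.
$$
For $t<T$ the elements of $S$ precede all clock variables. For $t=T$ all nonbasic
clock variables have gain at most $-1$. So $S$ is dominant.

Suppose that $V$ is finished and $t<T$. Then every nonbasic variable outside
$S(B)$ has $\hi\le1/\Omega_j$, while $Q/2\ge2\alpha$. The dormant variables and the
$p_k,q_k$ with $k\ge t+2$ come after $q_{t+1}$. So $S(B)$ is dominant.
\end{proof}

\subsection{The condition of the bases}

A loss of a factor $N$ at each level would be fatal here. It is avoided by a
telescoping sum.

\begin{proposition}\label{pro:inverse}
Let $B$ be idle or belong to $\BB_j$, and let $x$ be supported on $B$ with
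$\|Fx\|_\infty\le1$. Then $\|x\|_\infty$ and $|\sum_kq_k|$ are at most
$\kappa_j:=\Omega_jR$.
\end{proposition}

\begin{proof}
The variables of a settled digit are bounded by $1$ in absolute value.
By~\eqref{eq:ae}, the settled digits contribute at most $4$ to
row~\eqref{eq:old}.

If the current command is \Call, \Unload, or \Reset, the old variables therefore
solve a system for $P'$ whose right-hand side is bounded by~$5$. By induction, they
are bounded by $5\kappa_{j-1}$, and so is the sum of the $q_k$ of~$P'$. Each
difference $p_k-q_k$ of $P'$ is bounded by~$5$.

In all other cases the old structural variables vanish. At most one digit is
unsettled. Since $a_{ri}\ge1/R$, the two basic variables in Table~\ref{tab:test}
are bounded by $5R+1$, and the structural ones among them have absolute values of
sum at most $5R$. All other workers are bounded by~$5$, and those among them that
are structural are bounded by~$1$, except for at most one~$h_r$.

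On the clock of $P'$, each form $I_l-I_0$ is a linear combination of $\sum_kq_k$
and of the differences $p_k-q_k$, with coefficients bounded by $3Q$. On the
variables $z,h,y$ its coefficients are bounded by $4Q$. In all cases we obtain
$$
 \Phi:=\max_l|(I_l-I_0)^Tx|\le15Q\kappa_{j-1}+30QR\le45Q\kappa_{j-1}.
$$

We turn to the new clock. By~\eqref{eq:c1}, $|p_k-q_k|\le1$ and $|\bar p_k|\le1$.
By~\eqref{eq:c2}, $|q_k|$ and $|\bar q_k|$ are at most $Q+2\Phi$, and so
$|p_k|\le Q+1+2\Phi$. Now add up the rows~\eqref{eq:c2} of the cells that are on.
If $B$ is idle, the terms $(I_{k-1}-I_k)^Tx$ vanish. If $B\in\BB_j$, these cells are
$1,\dots,t$ and the terms add up to $(I_0-I_t)^Tx$. Hence
$|\sum_kq_k|\le QT+\Phi$. All the bounds obtained are at most
$100Q\kappa_{j-1}\le\kappa_j$.
\end{proof}

\subsection{Leaving variables}

It remains to control the ratio tests. We begin with the clock.

\begin{lemma}\label{le:values}
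Let $\lambda>0$ and $x\ge0$. Suppose that for all $k$ we have $q_k\bar p_k=0$ and
$|(I_{k-1}-I_k)^Tx|\le\lambda X/4$, and that the left-hand sides of~\eqref{eq:c1}
and~\eqref{eq:c2} lie in $[0.8\lambda X,1.2\lambda X]$. Then all sums
$p_k+\bar p_k$ and $q_k+\bar q_k$ lie in $[\lambda X/2,\,3Q\lambda X]$.
\end{lemma}

\begin{proof}
Since $q_k=0$ or $\bar p_k=0$, row~\eqref{eq:c1} gives
$0\le p_k-q_k\le1.2\lambda X$. Then~\eqref{eq:c2} shows that $q_k+\bar q_k$ lies in
$[\lambda X/2,2Q\lambda X]$. Now use~\eqref{eq:c1} again.
\end{proof}

Put $\eta_j:=(2K-j)/(20K)$, so that $1/20\le\eta_j\le1/10$.

\begin{proposition}\label{pro:run}
Let $\lambda>0$, and consider a run of $P_j$ that starts at $B^0$ with
$|Fx-\lambda b|\le\eta_j\lambda b$ in each entry. Then the run ends at $B^*$, its
length is at most $R\lambda$, and all its states satisfy
$\|x\|_\infty\le3QX\lambda$. If $j\ge1$, it contains at least $N^j$ steps of
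positive length.
\end{proposition}

\begin{proof}
There is nothing to prove for $j=0$. Let $j\ge1$ and write $\eta:=\eta_j$. By
homogeneity we may assume that $\lambda=1$. Let $u$ be the initial value of $Fx$.
Its entries in the rows~\eqref{eq:old} and~\eqref{eq:digit} are denoted by $u_r$
and $u_{ri}$. They lie in $[1-\eta,1+\eta]$.

We show by induction on the number of steps that $\|x\|_\infty\le3QX$ and that the
steps behave as follows.
\begin{enumerate}
\item[(a)] When $p_k$ or $q_k$ enters, $\bar p_k$ or $\bar q_k$ leaves,
respectively.
\item[(b)] Under $\Test(r,i)$, the basic pair follows one of the two paths
$$
 \{s,\bar y\}\to\{s,z\}\to\{h,z\}\to\{h,y\},\qquad
 \{s,\bar y\}\to\{z,\bar y\}\to\{h,\bar y\}.
$$
\item[(c)] Under $\Return(r)$, the variable $s_r$ replaces $h_r$. Under \Clear,
$\bar y_{ri}$ replaces $y_{ri}$.
\item[(d)] Under \Unload\ and \Reset, a variable $\bar q_k$ or $\bar p_k$ of $P'$
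replaces the variable $q_k$ or $p_k$ of $P'$, respectively.
\item[(e)] Under \Call, the old variables perform a run of $P'$ that satisfies the
hypothesis of the proposition with $\lambda=1/R$.
\end{enumerate}
Such steps stay in $\BB_j$. Indeed, each command arrives at a finished basis. Then
the next cell is armed and turned on, and the worker basis belongs to the list of
the next command. Assume that the claims hold before the current step.

\smallskip
\emph{The drift is small.}
Apart from those of type (e) there are at most $N^4$ steps. In each of them $d^v$
has an entry that is at most $-1/2$, namely at the variable that is claimed to
leave (at $\bar y$ for the first step of a test). So each has length at most $9QX$.
Each \Call\ contributes at most $1$ to the length, by induction on~$j$. This remains
true if the current step is of type (e) and is cut short by a new variable. Hence
the length up to and including the current step is at most $9QN^7+N\le R$.

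We have $Fd^v=0$, and the rows of $F$ have $\ell_1$-norm at most~$R$.
So~\eqref{eq:step} implies that up to the end of the current step
\begin{equation}\label{eq:drift}
 \|Fx-u\|_\infty\le\e:=R^{-4}.
\end{equation}
In particular,
\begin{equation}\label{eq:cap}
 |z_{ri}+y_{ri}+\bar y_{ri}-u_{ri}|\le\e .
\end{equation}
The basic variable of a settled digit therefore stays positive unless the entering
variable belongs to the same digit.

\smallskip
\emph{The tests calibrate the old rows.}
Define the residual
$$
 \rho_r:=u_r-\sum_{i:\ y_{ri}\ \mathrm{basic}}e_iu_{ri}.
$$
By~\eqref{eq:ae}, \eqref{eq:drift}, and~\eqref{eq:cap}, if all digits of row $r$
are settled, then
\begin{equation}\label{eq:res}
 |(A'x')_r+s_r+h_r-\rho_r|\le5\e .
\end{equation}
We claim that after $i-1$ tests of row $r$,
\begin{equation}\label{eq:inv}
 (1-\eta)\beta_r\le\rho_r\le(1+\eta)\beta_r+2\delta_i .
\end{equation}
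This is true for $i=1$, as $\delta_1=1$ and $\beta_r\le1$. Consider the first step
of $\Test(r,i)$. Along this step, $s_r+a_{ri}z_{ri}$ is within $5\e$ of $\rho_r$,
and $z_{ri}+\bar y_{ri}$ is within $\e$ of $u_{ri}$.

If $\bar y_{ri}$ leaves, then $\rho_r\ge a_{ri}u_{ri}-7\e$. The test follows the
first path in (b), and the new residual is $\rho_r-e_iu_{ri}$. It is at least
$$
 (1-\eta)\big(\beta_r+(1-\theta)\delta_i\big)-7\e\ge(1-\eta)\beta_r
$$
and at most
$$
 (1+\eta)\beta_r+2\delta_i-0.9\,\theta\delta_i\le(1+\eta)\beta_r+2\delta_{i+1}.
$$
If $s_r$ leaves, the test follows the second path and the residual does not change.
In this case
$$
 \rho_r\le a_{ri}u_{ri}+7\e\le(1+\eta)(\beta_r+\delta_i)+7\e
       \le(1+\eta)\beta_r+2\delta_{i+1}.
$$
This proves~\eqref{eq:inv}.

After the last \Return, all $h_r$ vanish. We have
$2\delta_{D+1}+5\e\le3R^{-2}\le\beta_r/(20K)$. So~\eqref{eq:res}
and~\eqref{eq:inv} show that from then on, until \Clear\ begins,
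\begin{equation}\label{eq:calibrated}
 \big|(A'x')_r+s_r-b'_r/R\big|\le\eta_{j-1}\,b'_r/R\qquad\mbox{for all } r.
\end{equation}
Each \Call\ starts at the slack basis of $P'$. Thus~\eqref{eq:calibrated} is the
hypothesis needed in~(e).

\smallskip
\emph{The old variables.}
Suppose first that the current step comes before the first \Call\ or belongs to
\Clear. Then $x'=0$. In each row $r$ that is not being tested in this step,
\eqref{eq:res} and~\eqref{eq:inv} give $s_r+h_r\ge0.9/R-5\e>0$. This bound also
holds during \Clear, where each $y_{ri}$ that was basic lies between $0$ and
$u_{ri}+\e$. Moreover, $s_r+h_r\le1.2$ in all rows.

Suppose next that the current step lies between these two periods and is not of
type~(e). Then the basis of $P'$ is idle, and the structural workers of $P'$
vanish. By~\eqref{eq:calibrated}, the slack variables of its worker rows are
positive, and Lemma~\ref{le:values} applies to $P'$ with $\lambda=1/R$. So the only
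old variable that can leave is the one named in~(d).

In steps of type (e) the old variables are at most $3QX/R$, by induction on~$j$.
In all cases, then, the clock variables of $P'$ are at most $3QX/R\le N^{-2}$, and
all old variables are at most~$1.2$.

\smallskip
\emph{The new clock.}
By~\eqref{eq:cap} and the bounds just obtained, the variables in the support of
$I_{k-1}-I_k$ have sum at most $2N^2$. Hence
$|(I_{k-1}-I_k)^Tx|\le8QN^2\le X/4$. Together with~\eqref{eq:drift}, this allows us
to apply Lemma~\ref{le:values} with $\lambda=1$ at the end of the current step. So
the clock variables are at most $3QX$. Of each pair $p_k,\bar p_k$ or
$q_k,\bar q_k$, the basic member stays positive unless the other one is entering.

\smallskip
\emph{Conclusion.}
We have now excluded every leaving variable other than those named in (a), (c),
and~(d). In a step of type (e), all new basic variables stay positive. So the
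ratio test is decided by the old variables, and the step restricts to a step
of~$P'$.

In (b), only the two members of the basic pair can leave. At $\{s,\bar y\}$ both
outcomes are allowed. At $\{s,z\}$ the variable $z$ stays positive
by~\eqref{eq:cap}, so $s$ leaves. At $\{z,\bar y\}$ the direction of $h$ has the
entry $1/a\ge1/2$ at $\bar y$. At $\{h,z\}$ the direction of $y$ has the entry
$a-e\ge1/R$ at $h$. By~\eqref{eq:step} these entries remain positive in $\tilde d$,
so $z$ leaves in both cases. This argument does not depend on how close the first
ratio test was to a tie.

The induction on the steps is complete. The run passes through all commands and
ends at~$B^*$. The $2T\ge N$ steps of type (a) have positive length by
Lemma~\ref{le:values}. This settles the count for $j=1$. For $j\ge2$, each of the
$N$ commands \Call\ contributes at least $N^{j-1}$ steps of positive length.
\end{proof}

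\subsection{Proof of Theorem~\ref{th:tech}}

Take $P_K$ with the schedule $\BB_K$. Part~1 was checked in \S\ref{se:def}. Since
$\Omega_K\le N$, part~2 follows from Propositions~\ref{pro:schedule}
and~\ref{pro:inverse}. Part~3 is Proposition~\ref{pro:run} with $\lambda=1$,
because $\eta_K=1/20$ and $3QX\le R$. \hfill$\Box$

\end{document}
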